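\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\defeq}{\stackrel{\rm def}{=}}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\title{Stable resolvent estimates in the plane\\ characterize hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
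\maketitle

\begin{abstract}
We consider semiclassical Schr\"odinger operators on $\RR^2$ whose metric, magnetic potential and electric potential are trivial outside a ball, with no assumption on the trapped trajectories. We prove that a polynomial resolvent bound holds for all $C^2$-small perturbations of such an operator if and only if the chain recurrent part of its trapped set is uniformly hyperbolic. In that case there is a resonance free strip of width proportional to $h$, and the loss on the real axis is logarithmic. In every other case an arbitrarily small perturbation produces resonances at distance $\cO(h^\infty)$ from the real axis. The main new ingredient is a closing lemma for trapped trajectories in which only the coefficients of the operator are changed.
\end{abstract}

\noindent{\bf Keywords:} quantum scattering, resolvent estimates, hyperbolic trapped set, closing lemma.

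\section{Statement of Results}\label{in}

We determine which operators in the plane satisfy the resolvent estimate of Nonnenmacher and Zworski \cite{NZ2} in a way that survives perturbation. That estimate was proved for thin hyperbolic trapped sets, and in dimension two the thinness condition has since been removed \cite{BD,V1,V2,Tao}. We show that the remaining hypothesis, hyperbolicity, is forced by any stable polynomial bound. It follows that a stable polynomial bound always improves to a spectral gap with a logarithmic loss.

The operators we study are
\begin{equation}\label{eq:P}
P(h)=\frac1{\sqrt{\bar g}}\sum_{i,j=1}^2(hD_{x_i}+A_i)\sqrt{\bar g}\,g^{ij}(hD_{x_j}+A_j)+V,\qquad x\in\RR^2,\quad \bar g=1/\det(g^{ij}).
\end{equation}
The coefficients are real and smooth, $(g^{ij})$ is positive definite, and
\[
g^{ij}=\delta_{ij},\quad A=0,\quad V=-1\qquad\text{for }|x|\ge R_0 .
\]
We assume that $0$ is a regular value of $V$ and that $\{V\le0\}$ is connected. We identify $P(h)$ with its symbol $p=|\xi+A|_g^2+V$, and denote by $\cS$ the set of these symbols, with $R_0$ fixed. It carries the $C^2$ topology on the coefficients. Thus a {\em perturbation} of $p$ is a real polynomial $q$ of degree at most two in $\xi$, with smooth coefficients supported in $|x|\le R_0$, and $\|q\|$ denotes the $C^2$ norm of these coefficients.

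Fix $\chi\in C_c^\infty(\RR^2)$ equal to $1$ near $\{|x|\le R_0\}$. The truncated resolvent
\[
R_\chi(z,h)\defeq\chi(P(h)-z)^{-1}\chi,\qquad \Im z>0,
\]
continues meromorphically across the real axis near $z=0$. Its poles are the {\em resonances}.

The energy shell $\Sigma=p^{-1}(0)$ is a connected noncompact three-manifold, on which the flow $\varphi_t=\exp tH_p$ preserves a volume and has no fixed point. The {\em trapped set} $K\subset\Sigma$ is the union of the bounded trajectories. It is compact and lies over $\{|x|<R_0\}$. Its {\em chain recurrent set} $\cR$ consists of the points lying, for every $\eps>0$, on a closed chain of trajectory segments in $K$ of lengths at least $1$, with jumps smaller than $\eps$. The set $\cR$ contains all limit sets of trapped trajectories. A compact invariant set is {\em hyperbolic} if it is empty, or if over it there is an invariant splitting
\[
T\Sigma=\RR H_p\oplus E^-\oplus E^+,\qquad \|d\varphi_{\pm t}|_{E^\mp}\|\le Ce^{-t/C},\quad t\ge0 .
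\]
Our main result is the following.

\begin{thm}
For $p\in\cS$ the following conditions are equivalent.
\begin{enumerate}
\item[(i)] The chain recurrent set of $p$ is hyperbolic.
\item[(ii)] For every symbol in some neighbourhood of $p$ there are $\beta,c,C,h_0>0$ such that, for $h<h_0$, $R_\chi$ has no poles in $\Omega(h)=[-h,h]-i[0,\beta h]$ and
\begin{equation}\label{eq:res}
\|R_\chi(z,h)\|_{L^2\to L^2}\le C\,h^{-1+c\Im z/h}\log(1/h),\qquad z\in\Omega(h).
\end{equation}
\item[(iii)] For every symbol in some neighbourhood of $p$ there is $M$ such that $\|R_\chi(0,h)\|_{L^2\to L^2}\le h^{-M}$ for small $h$.
\item[(iv)] For every symbol in some neighbourhood of $p$ the trapped set has volume zero.
\end{enumerate}
If these conditions fail, every neighbourhood of $p$ contains a symbol which has resonances $z_j=\cO(h_j^\infty)$ along a sequence $h_j\to0$.
\end{thm}

The constants in (ii) and (iii) may depend on the symbol in any way. Condition (i) involves no topological pressure. It also allows arbitrary tangencies along the trajectories of $K\setminus\cR$, so $K$ itself need not be hyperbolic. Polynomial bounds without hyperbolicity do occur, for instance at degenerate closed geodesics \cite{CW}. The theorem says that within $\cS$ such behaviour is never stable.

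Call a closed trajectory {\em elliptic} if its linearized Poincar\'e map has trace in $(-2,2)$, and let $\cE\subset\cS$ be the open set of symbols having such a trajectory on $\Sigma$. The classical part of the theorem is the next statement.

\begin{prop}\label{p:dyn}
If $p\in\cS\setminus\overline{\cE}$, then the chain recurrent set of $p$ is hyperbolic.
\end{prop}

In particular, on an open dense subset of $\cS$, either \eqref{eq:res} holds or there is an elliptic closed trajectory.

The estimate \eqref{eq:res} goes back to Ikawa \cite{Ik} and to Nonnenmacher--Zworski \cite{NZ1,NZ2}, under a pressure condition and in any dimension. The logarithm cannot be removed when $K\neq\emptyset$ \cite{BBR}. The implication (i)$\Rightarrow$(ii) rests on Vacossin's theorem \cite{V1}, which builds on \cite{BD,DJN}. We only add an ordering of the pieces of $\cR$, in the spirit of \cite{DV}. The new content of the theorem is the converse.

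For arbitrary Hamiltonians on compact energy shells, the dichotomy between hyperbolicity and elliptic orbits is due to Newhouse \cite{Ne}. It depends on the closing lemma \cite{Pu,PR}, whose perturbations are localized in phase space. A change of the coefficients of \eqref{eq:P} cannot be localized in this way: it acts on every trajectory passing over its support. For this reason Rifford's closing lemma for metrics \cite{Ri} is in the $C^1$ topology, which is too weak here. Contreras and Mazzucchelli \cite{CM} proved the dichotomy for geodesic flows of closed surfaces without a closing lemma, using global contact topology. That is not available for a trapped set. Even the existence of one closed orbit in an isolated invariant set of a three-dimensional Reeb flow is stated as a conjecture in \cite{HL}.

In \S\ref{s:per} we show that the closed trajectories of $p\notin\overline\cE$ are uniformly hyperbolic. For metrics this is a theorem of Contreras and Paternain \cite{CP}. Our proof uses the link between spectral gaps and exponential dichotomies \cite{Jo}. In \S\ref{s:close} we prove the closing lemma. We keep Pugh's choice of the two points to be joined, but realize his pushes by thin oscillating perturbations, which act only weakly on the trajectories crossing them. The remaining errors are then cancelled all at once by a fixed point argument. The resolvent estimates are in \S\ref{s:res}.

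We use the following standard facts \cite{FH,Co}. Let $\Lambda\subset K$ be the closure of the union of the closed trajectories. If $\Lambda$ is hyperbolic, it is locally maximal and is a finite disjoint union of transitive {\em basic sets} $\Lambda_a$. Write $\Lambda_b\to\Lambda_a$ if some trajectory outside $\Lambda$ tends to $\Lambda_b$ as $t\to-\infty$ and to $\Lambda_a$ as $t\to+\infty$. Then $\cR$ is hyperbolic if and only if
\begin{equation}\label{eq:axA}
\begin{gathered}
\Lambda\text{ is hyperbolic, it contains both limit sets of every point of }K,\\
\text{and the relation }\to\text{ has no cycle.}
\end{gathered}
\end{equation}
In that case $\cR=\Lambda$. Since $\cR$ is upper semicontinuous in $p$ and hyperbolicity persists, (i) is an open condition.

\section{Closed trajectories}\label{s:per}

Let $\pi(x,\xi)=x$, and let $N_\rho=T_\rho\Sigma/\RR H_p$, with its symplectic form $\omega$. Along a trajectory we write the linearized flow on $N$ as $\dot u=L(t)u$. For $u\in N_\rho$ let $y(u)$ be the signed $g$-area spanned by $d\pi H_p$ and $d\pi\,u$. This is the speed $2\sqrt{-V}$ times the normal displacement. Define $Y\in N_\rho$ by $y=\omega(\cdot,Y)$.

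Where $V<0$, $y$ and its time derivative are coordinates on $N$. Since $0$ is a regular value of $V$, a trajectory meets $\{V=0\}$ only at isolated times. Hence a solution with $y(u)=0$ on an interval vanishes. By compactness,
\begin{equation}\label{eq:obs}
\dot u=Lu+fY\quad\Longrightarrow\quad \sup_{[0,1]}|u|\le C\big(\|y(u)\|_{L^2(0,1)}+\|f\|_{L^2(0,1)}\big).
\end{equation}
By duality, any value $u(1)$ can be reached from $u(0)=0$ with $\|f\|_{L^2(0,1)}\le C|u(1)|$. Both statements are uniform over trapped trajectories and locally uniform in $p$.

For a closed trajectory $\gamma$ let $M_\theta$, $\theta\in{\mathbb C}$, be the monodromy of
\begin{equation}\label{eq:theta}
\dot u=Lu+\theta\,y(u)\,Y .
\end{equation}
Its solutions satisfy $\frac{d}{dt}\omega(u,\bar u)=(\bar\theta-\theta)|y(u)|^2$. Integrating over a period, we see that
\begin{equation}\label{eq:real}
\tr M_\theta\in[-2,2]\quad\Longrightarrow\quad\theta\in\RR .
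\end{equation}

\begin{lem}\label{l:franks}
Suppose that $\theta$ is real and small and that $|\tr M_\theta|<2$. Then there are perturbations $q$ with $\|q\|\le C|\theta|$ such that $p+q$ has a closed trajectory arbitrarily close to $\gamma$, with trace arbitrarily close to $\tr M_\theta$. The constant $C$ is independent of $\gamma$ and locally uniform in $p$.
\end{lem}

\begin{proof}
Let $x(t)=\pi\gamma(t)$, with $V(x(0))<0$, and let $\eta>0$. Two different branches of $x(t)$ cannot pass through a point of $\{V<0\}$ in the same direction. So over $\{V\le-\eta\}$ there are only finitely many crossings at an angle at most $180^\circ-\eta$. Choose a smooth periodic function $b(t)\in[0,1]$ which vanishes near these crossing times, near the times when $x(t)=x(0)$, and where $V\ge-2\eta$. We can have $b=1$ outside a set whose measure tends to $0$ with $\eta$.

Let $(t,n)$ be normal coordinates along the immersed curve, let $e$ be the unit vector along $\partial_t$, and put
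\begin{equation}\label{eq:ell}
\ell(x,\xi)\defeq\sqrt{-V}+\langle\xi+A,e\rangle .
\end{equation}
On $\Sigma$ we have $\ell=\sqrt{-V}(1+\cos\phi)$, where $\phi$ is the angle between the velocity and $e$. Take $\psi\in C_c^\infty((-1,1))$ with $\psi(s)=s^2$ for $|s|\le1/2$. Let $q$ be the sum, over the sheets of the normal coordinates, of
\[
\pm\tfrac12\theta\,b(t)\,w^2\psi(n/w)\,\ell^2 .
\]
For small $w$, any other branch meeting the support of a sheet has direction within $2\eta$ of $-e$. In particular at most two sheets overlap. Derivatives of order at most two carry a factor $w$ unless both fall on $\psi$. Hence $\|q\|\le C|\theta|$ for small $w$.

Consider trajectories starting within $c_\gamma w$ of $\gamma(0)$. Their own sheet contributes $\pm\frac12\theta bn^2\ell^2$. This term vanishes to second order on $\gamma$, and with the right sign it adds $\theta b\,y(u)Y$ to the linearized equation. On the other sheets $\ell=\cO(\eta^2+w)$. For small $w$ they therefore contribute $\cO(\eta^4w)$ to $dq$ and $\cO(\eta^4)$ to $d^2q$.

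So the return map $F$ satisfies $|F(0)|\le C_\gamma\eta^4w$. On the ball of radius $c_\gamma w$, $dF$ is as close to $M_\theta$ as we like once $\eta$, and then $w$, are small. Since $1-M_\theta$ is invertible, $F$ has a fixed point in this ball.
\end{proof}

\begin{lem}\label{l:star}
Let $p\in\cS\setminus\overline\cE$. Then $\Lambda$ is hyperbolic. Moreover, for $\|q\|$ small, all closed trajectories of $p+q$ lie within distance $C\|q\|$ of $\Lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{l:franks} there are $\theta_0>0$ and a convex neighbourhood $\cN$ of $p$ with this property: for every closed trajectory $\gamma$ of every symbol in $\cN$, $\tr M_\theta\notin(-2,2)$ for real $|\theta|<\theta_0$. The function $\tr M_\theta$ is entire. By \eqref{eq:real} and the open mapping theorem it cannot equal $\pm2$ for such $\theta$ either. Thus $M_\theta$ is hyperbolic for $|\theta|<\theta_0$.

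In particular $\gamma$ is hyperbolic, so for $f\in L^2(\RR)$ the equation $\dot u=Lu+fY$ has a unique solution $u_f\in L^2(\RR)$. The bounded operator $Gf\defeq y(u_f)$ is self-adjoint, because for real $f_1,f_2$
\[
\tfrac{d}{dt}\,\omega(u_{f_1},u_{f_2})=f_2\,y(u_{f_1})-f_1\,y(u_{f_2}).
\]
It commutes with translation by the period. Hence it is a direct integral of compact self-adjoint operators acting on quasi-periodic functions. An eigenvalue $\mu\ne0$ of one of these gives a solution of \eqref{eq:theta}, with $\theta=1/\mu$, whose Floquet multiplier has modulus one. Therefore $\|G\|\le1/\theta_0$, and \eqref{eq:obs} gives $\|u_f\|_{L^2(\RR)}\le C\|f\|_{L^2(\RR)}$.

Let $v=v^-+v^+$ be the stable and unstable decomposition of $v\in N_{\gamma(0)}$. Choose $f$ supported in $[0,1]$, with $\|f\|_{L^2}\le C|v|$, which steers $0$ to $d\varphi_1v$. Then $u_f=d\varphi_tv^-$ for $t\ge1$ and $u_f=-d\varphi_tv^+$ for $t\le0$. So
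\[
\int_0^\infty\big(|d\varphi_tv^-|^2+|d\varphi_{-t}v^+|^2\big)\,dt\le C|v|^2 .
\]
This holds at every point of every $\gamma$, with one constant. It bounds the two projections and, by iteration, gives exponential decay with uniform constants. Such a splitting passes to the closure, so $\Lambda$ is hyperbolic.

Finally, continue a closed trajectory of $p+q$ along $p+sq$, as $s$ decreases from $1$. Its normal variation is the periodic solution of the linearized equation with a source of size $\cO(\|q\|)$. By the uniform dichotomy this variation is $\cO(\|q\|)$, and hence so is the derivative of the logarithm of the period. The periods stay bounded and all the closed trajectories met are hyperbolic. So the continuation reaches $s=0$, having moved by $\cO(\|q\|)$.
\end{proof}

\section{A closing lemma}\label{s:close}

\begin{prop}\label{p:close}
Let $p\in\cS$, and suppose that $\Lambda$ is hyperbolic but that \eqref{eq:axA} fails. Then $\Lambda$ has a neighbourhood $U$ such that, for perturbations $q$ with $\|q\|$ arbitrarily small, $p+q$ has a closed trajectory which leaves $U$.
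\end{prop}

Together with Lemma \ref{l:star}, this proves Proposition \ref{p:dyn}.

We first explain the idea. Suppose that a trajectory returns to within $\delta$ of its starting point, and that all its other returns are $\delta$-separated. We push it back onto itself by perturbations supported in strips of width $w$, a small multiple of $\delta$. There may be $\delta^{-2}$ other strands crossing these strips, too many to avoid. But if the perturbation oscillates across the strip, a strand at distance $d$ in phase space receives only a fraction $(w/d)^3$ of the push. As the space of strands has dimension two, these fractions have a small sum. They can therefore be cancelled by further perturbations of the same kind.

\subsection{Thin perturbations}

A {\em box} at a point $\rho_0\in K$ over $\{V<0\}$ consists of the following data.
\begin{itemize}
\item Affine coordinates $(x_1,x_2)$, centred at $\pi\rho_0$, with $\dot x_1>0$ at $\rho_0$.
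\item Two small closed discs $S\Subset\tilde S$ around $\rho_0$ in $\Sigma\cap\{x_1=0\}$.
\item A small interval $I$ centred at $0$.
\end{itemize}
The trajectory through $z\in\tilde S$ projects locally to a graph $x_2=f_z(x_1)$. Let $\gamma_z$ and $\gamma_z^+$ be its parts over $I$ and $2I$. The union of the curves $\pi\gamma_z^+$ is the {\em zone} of the box.

Fix $\Psi\in C_c^\infty((-1,1))$ with $\Psi''(0)=0$ and $\Psi'''(0)=1$. For $z\in S$, $c\in T_zS$ and small $w>0$ put
\begin{equation}\label{eq:bump}
q_{z,c}\defeq w\,\Psi''(y/w)\,b(x_1)\,\ell^2,\qquad y\defeq x_2-f_z(x_1).
\end{equation}
Here $\ell$ is given by \eqref{eq:ell}, where $e$ is now the unit tangent to the level curves of $y$, oriented by $x_1$.

We choose $b\in C_c^\infty(I)$ as follows. On $\gamma_z$ the Hamilton field of \eqref{eq:bump} is $b\ell^2H_y$. Since $\{y,H_py\}\neq0$, the vectors $H_y$ along $\gamma_z$, transported to $z$, span $N_z\simeq T_zS$. So there is a function $b$, linear in $c$ and with all derivatives $\cO(|c|)$, for which the integral of the transported field equals $c$. Then $\|q_{z,c}\|\le C|c|/w$.

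Take finitely many boxes, any finite set of points $z_\nu$ in their discs $S$, and
\[
q=\sum_\nu q_{z_\nu,c_\nu},\qquad \eps\defeq\frac1w\sum_\nu|c_\nu|,\qquad\text{so that }\ \|q\|\le C\eps .
\]
Let $\sigma$ be a segment of a trajectory of $p$, of bounded length, whose endpoints project at distance at least $2w$ from all the curves $\pi\gamma_{z_\nu}$. Follow the flow of $p+q$ from the initial point of $\sigma$ to a section of $\Sigma$ through its final point, and call the resulting displacement $\Delta(\sigma)$. Put
\[
d_\nu(\sigma)\defeq\min\big(1,\dist(\gamma_{z_\nu},\,\sigma\setminus\gamma^+_{z_\nu})\big).
\]

\begin{lem}\label{l:bump}
There are $C$, and a function $\vartheta(w)\to0$ as $w\to0$, depending only on $p$, the boxes and the bound on the length, such that for $\eps\le1/C$
\begin{equation}\label{eq:kick}
\begin{gathered}
\Big|\Delta(\sigma)-\sum_{\gamma_{z_\nu}\subset\sigma}L_\nu c_\nu\Big|\le C\eps\sum_{\gamma_{z_\nu}\subset\sigma}|c_\nu|+C\sum_\nu|c_\nu|\,k_w(d_\nu(\sigma)),\\
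k_w(d)\defeq\min\big(1,(w/d)^3\big)+\vartheta(w)\,w^2 .
\end{gathered}
\end{equation}
Here $L_\nu$ is the linearized flow of $p$ from $z_\nu$ to the final section.
\end{lem}

\begin{proof}
Let $\kappa_\nu=1$ if $\gamma_{z_\nu}\subset\sigma$, and $\kappa_\nu=\min(1,w/d_\nu)$ otherwise. Note that $\kappa_\nu\ge w$. We first consider one term \eqref{eq:bump} and drop the index. With $\Phi(s,t)$ the linearized flow along $\sigma$, the first order response is
\begin{equation}\label{eq:lin}
(x^1,\xi^1)(s)=\int_0^s\Phi(s,t)\Big(\Psi'''(y/w)\,b\ell^2H_y+w\,\Psi''(y/w)\,H_{b\ell^2}\Big)\Big|_{\sigma(t)}dt .
\end{equation}
We claim that
\begin{equation}\label{eq:one}
|x^1|\le C|c|\kappa^2,\quad|\xi^1|\le C|c|\kappa,\quad\int|\partial_x^2q_{z,c}|\,dt\le \frac{C|c|\kappa}w,\quad\int|\partial_\xi dq_{z,c}|\,dt\le C|c|\kappa ,
\end{equation}
where the two integrands may be evaluated anywhere within $w$ of $\sigma(t)$. We also claim that at the final time \eqref{eq:lin} is $\cO(|c|k_w(d))$, apart from the contribution $Lc$ of $\gamma_z$ itself.

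The segment makes a bounded number of visits to a small disc containing the zone, and its direction changes little during each. There are two kinds of visit.

{\em The direction is close to $e$.} Then $\pi\sigma$ is a graph solving the same second order equation as $f_z$. So for some $d'$ we have $|y|+|\dot y|\asymp d'$ throughout the visit, and all time derivatives of $y$ are $\cO(d')$. Either the visit is $\gamma_z$ itself, or $d'\ge d/C$. If $d'\le Cw$ the claims are immediate.

Otherwise $|\dot y|\asymp d'$ where $|y|=\cO(w)$, and this lasts a time $\cO(w/d')$. That gives the last two bounds in \eqref{eq:one}. Each integration by parts in \eqref{eq:lin} gains a factor $w/d'$. We can do three in the first term and two in the second, which has an additional factor $w$. At the final time there are no boundary terms. At an intermediate time the first boundary term is $\cO(|c|\kappa)$, and it has no $x$ component because $H_y$ is vertical. The other boundary terms are $\cO(|c|\kappa^2)$.

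{\em The direction stays away from $e$.} This case includes tangencies with reversed direction. Since $1+\cos\phi=\sin^2\phi/(1-\cos\phi)$, along $\sigma$ we have $\ell=\dot y^2m$. Here and below $m$ denotes various functions with bounded derivatives. The integrand of \eqref{eq:lin} is therefore $|c|$ times $\Psi'''\dot y^4m+w\Psi''\dot y^2m$. Integrating by parts we obtain, up to boundary terms,
\[
\int\Psi'''(y/w)\,\dot y^4m=w\int\Psi''(y/w)\,\dot y^2m=w^2\int\Psi'(y/w)\,(\dot y\,m+\ddot y\,m).
\]
The boundary terms are as before, with $w$ in place of $\kappa$. The last integral is at most $C\int_{|y|\le w}(|\dot y|+|\ddot y|)\,dt$. This tends to $0$ with $w$, uniformly for $y$ bounded in $C^3$. Indeed this follows from Arzel\`a--Ascoli, since a $C^2$ function has $\dot y=\ddot y=0$ almost everywhere on $\{y=0\}$. This defines $\vartheta$.

Within $w$ of $\sigma$ we have $|\ell|\le C(\dot y^2+w)$. For $F\in C_c^\infty(\RR)$ one integration by parts gives $\int F(y/w)\dot y^2\,dt=\cO(w)$. The last two bounds in \eqref{eq:one} follow, with $w$ in place of $\kappa$. This proves both claims.

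We now return to the sum $q$. By Gronwall's inequality the perturbed trajectory stays within $C\eps w\le w$ of $\sigma$. Let $r$ be the supremum of its difference from $\sigma+(x^1,\xi^1)$, and let $a_j=w^{-1}\sum|c_\nu|\kappa_\nu^j$. Duhamel's formula and \eqref{eq:one} give
\[
r\le Ca_1(wa_2+r)+C(wa_1+r)^2 .
\]
We have $a_1\le\eps$ and $wa_1\le a_2$, and H\"older's inequality gives $a_1a_2\le a_0a_3$. Hence
\[
r\le Cwa_1a_2\le C\eps\sum_\nu|c_\nu|\kappa_\nu^3 .
\]
The perturbed trajectory ends on $\Sigma$, since $q$ vanishes at both of its ends. Projecting to the section along the flow yields \eqref{eq:kick}.
\end{proof}

\subsection{Choice of an almost closed trajectory}\label{s:choice}

Assume the hypotheses of Proposition \ref{p:close}. Replacing $p(x,\xi)$ by $p(x,-\xi)$ reverses time, so we may suppose that one of the following holds:
\begin{enumerate}
\item[(a)] the forward limit set of some $\rho\in K$ is not contained in $\Lambda$;
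\item[(b)] the relation $\to$ has a cycle.
\end{enumerate}

Since $\Lambda$ is locally maximal, there are finitely many boxes, with discs disjoint from $\Lambda$, such that every trajectory in $K\setminus\Lambda$ meets the interior of one of the inner discs. From now on $S$ and $\tilde S$ denote the disjoint unions of their discs. By compactness, for every neighbourhood $W$ of $\Lambda$ there is $\tau(W)$ such that
\begin{equation}\label{eq:hit}
\text{each point of $K\setminus W$ meets the interior of $S$ at some time $|t|\le\tau(W)$.}
\end{equation}
We may take the short segments $\pi\tilde S$ pairwise non-parallel. Then no trajectory stays over their union for a unit of time. After shrinking the intervals $I$, the same is true for a neighbourhood of the union $Z$ of the zones. We take for $U$ a neighbourhood of $\Lambda$ whose closure misses $\tilde S$.

We treat case (a), and return to (b) at the end. The trajectory of $\rho$ is not closed and crosses $S$ infinitely often. Let $X$ be the set of its crossings of $\tilde S$ during $[0,t]$, and let $\delta$ be the least distance from a point of $X\cap S$ to another point of $X$. Then $\delta\to0$ as $t\to\infty$. Along a subsequence, which we fix, the pairs attaining $\delta$ converge to a point $\rho_*\in K\cap S$. Its trajectory is not closed, since $\rho_*\notin\Lambda$.

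Choose one more box, the {\em pushing box}, at a forward limit point $\rho_\infty$ of $\rho_*$, with zone disjoint from $Z$. Let $z_m^*\to\rho_\infty$ be crossings of its disc by the trajectory of $\rho_*$, at increasing times.

We may assume that the curves $\pi\gamma^+_{z_m^*}$ are pairwise disjoint. To see this, note that along a subsequence $(f_{z^*_m}-f_{\rho_\infty})/|z_m^*-\rho_\infty|$ converges to a nonzero Jacobi field. Centre the box at a point where this field does not vanish, shrink it, and keep a subsequence along which $|z_m^*-\rho_\infty|$ decreases fast.

Let $H_m$ be the Poincar\'e map from $(\tilde S,\rho_*)$ to the disc of the pushing box at $z_m^*$, and let $D_m=dH_m(\rho_*)$. The determinants of the $D_m$ are bounded above and below in absolute value. The next lemma is the two-dimensional case of Pugh's linear algebra \cite{Pu,PR}.

\begin{lem}\label{l:pugh}
For every $n$ there are a Euclidean norm $|\cdot|_*$ and $2n$ increasing indices, relabelled $1,\dots,2n$, with the following property. Put $r_m=\min_{|u|_*=1}|D_mu|$. Every $v$ with $|v|_*=1$ is a sum $v_1+\dots+v_{2n}$ in which $|D_mv_m|\le2r_m/n$, and every partial sum is within $*$-distance $3/4$ of $0$ or of $v$.
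\end{lem}

\begin{proof}
If a subsequence of $D_m$ converges to $D$, take $|u|_*=|Du|$, late indices in this subsequence, and $v_m=v/2n$.

Otherwise we may assume that $D_m/\|D_m\|$ converges to a map of rank one. Let $s$ span its kernel, and let $s,u$ be an orthonormal basis. Declare $Js$ and $u$ to be $*$-orthonormal, and let $e_m$ be a $*$-unit vector with $|D_me_m|=r_m$. Keep the first $n$ indices and take $J$ large. For these indices $e_m$ is then as close to $\pm u$ as we like in the norm $|\cdot|_*$. With $J$ fixed, the later $e_m$ tend to $\pm Js$, and we keep $n$ very late indices. We choose the signs to be positive.

The two averages of the $e_m$ form an almost orthonormal basis. Expanding $v$ in this basis gives the $v_m$. The partial sums lie near the legs of a right triangle with hypotenuse $v$, and every point of the legs is within $1/\sqrt2$ of $0$ or $v$.
\end{proof}

We are given a small $\eps_1>0$ and want $\|q\|\le C\eps_1$. The parameters will be chosen in the order
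\[
M_1,\quad n,\quad M_2,\quad B,\quad \delta ,
\]
the first four large and the last small. Constants $C$ depend only on $p$ and the boxes. Constants $C_n$ may also depend on $n$ and $M_1$. We write $o(1)$ for quantities tending to $0$ with $\delta$.

Start with the pair attaining $\delta$, and let $\delta_*$ be its $*$-distance. If two points of $X$ within $*$-distance $B\delta_*$ of the pair are less than $0.9\,\delta_*$ apart, replace the pair by them and update $\delta_*$. This process stops, and it moves the pair by at most $C_nB\delta$. We obtain crossings $z'$ and $z''$, at times $t'<t''$, such that $\delta_*=|z'-z''|_*\le C_n\delta$ and
\begin{equation}\label{eq:sel}
\text{the points of $X$ within $B\delta_*$ of $z',z''$ are $0.9\,\delta_*$-separated for $|\cdot|_*$.}
\end{equation}
Both points tend to $\rho_*$, so $t''-t'\to\infty$.

Lemma \ref{l:pugh} gives points $\hat z_0=z'',\hat z_1,\dots,\hat z_{2n}=z'$ in $\tilde S$. By \eqref{eq:sel} they are at $*$-distance at least $0.15\,\delta_*$ from $X\setminus\{z',z''\}$. For small $\delta$,
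\begin{equation}\label{eq:jump}
j_m\defeq H_m(\hat z_m)-H_m(\hat z_{m-1})\quad\text{satisfies}\quad|j_m|\le3r_m\delta_*/n .
\end{equation}
We define a closed curve $\Gamma$ with $2n$ jumps. It starts along the trajectory of $z''$. Just after passing the pushing box near $z_m^*$, it jumps from the trajectory of $\hat z_{m-1}$ to that of $\hat z_m$. After the last jump it lies on the trajectory of $z'$, which it follows until it reaches $z''$. The part before the last jump has length at most $C_n$, and we call it the {\em moving part}.

Put $\delta_1=\delta_*/C_n$, with $C_n$ large, and $\sigma_m=r_m\delta_*/10$. We need two separation properties.
\begin{enumerate}
\item[(S1)] Every crossing of $S$ by $\Gamma$ is at distance at least $\delta_1$ from its other crossings of $\tilde S$.
\item[(S2)] The crossings of the disc of the pushing box by $\Gamma$ within $B\sigma_m$ of $H_m(\hat z_{m-1})$ are $\sigma_m$-separated.
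\end{enumerate}
Two crossings on the moving part are $1/C_n$ apart, because the trajectory of $\rho_*$ is not closed. For two crossings off the moving part, (S1) follows from the definition of $\delta$. In all other cases flow both crossings back to $\tilde S$ near $\rho_*$. A crossing on the moving part becomes one of the $\hat z_m$, and a crossing off it becomes a point of $X\setminus\{z',z''\}$. Then use \eqref{eq:sel}, the bound $0.15\,\delta_*$, and $|D_mu|\ge r_m|u|_*$.

We call the crossings in (S2) the {\em sites of group $m$}. Cut $\Gamma$ into {\em steps} of bounded length, using at most $C$ cutting points per unit time. The cutting points lie outside a fixed neighbourhood of all zones and include the jumps. We arrange that the passage through each site is a step by itself, which does not meet $Z$.

A step which crosses $S$ is a {\em control step}. A {\em block} is a control step together with the steps following it, up to the next control step. By \eqref{eq:hit} and (S1) the number of blocks lies between $1$ and $C\delta_1^{-2}$. A block may be extremely long, since $\Gamma$ may stay near $\Lambda$.

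If $z$ is a crossing of $S$ or a site, then
\begin{equation}\label{eq:count}
\#\{\text{blocks passing within $r$ of }\gamma_z\}\le C_n(1+r/\delta_1)^2,\qquad r>0 .
\end{equation}
For $r\ge1/C_n$ this is the bound on the number of all blocks. For smaller $r$ the passages are outside a neighbourhood of $\Lambda$ depending only on $n$. By \eqref{eq:hit} each is within time $C_n$ of the moving part or of a crossing of $S$. These crossings lie in $C_n$ balls of radius $C_nr$ and are $\delta_1$-separated, which proves \eqref{eq:count}.

\subsection{Proof of Proposition \ref{p:close}}

Take a section of $\Sigma$ at each cutting point, with coordinates centred at the beginning of the next step. A perturbation supported near the zones defines a Poincar\'e map $F_k$ along the $k$th step. We have to solve the cyclic system $F_k(u_k)=u_{k+1}$. We measure sequences by
\[
|u|_\Gamma\defeq\sum_{\text{blocks}}\ \sup_{k\in\text{block}}|u_k| .
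\]

{\em Step 1: producing the jumps.} Fix $m$, and let $z_\nu$ be the sites of group $m$, with $z_0=H_m(\hat z_{m-1})$. Put $q_m=\sum q_{z_\nu,c_\nu}$, with width $w=\sigma_m/M_1$. Let $\Delta_\nu(c)$ be the displacement of the step through $z_\nu$, carried back to the disc by the flow of $p$. We want $\Delta_0=j_m$, and $\Delta_\nu=0$ for $\nu\neq0$. Define
\[
|c|_\Omega=\sum_\nu\Omega_\nu|c_\nu|,\qquad\Omega_\nu=(1+|z_\nu-z_0|/\sigma_m)^{1/2}.
\]
We have $\Omega_\mu\le\Omega_\nu(1+|z_\mu-z_\nu|/\sigma_m)^{1/2}$, and $|x|^{-5/2}$ is summable over separated subsets of the plane. So (S2), \eqref{eq:jump} and Lemma \ref{l:bump} give, on the ball $|c|_\Omega\le2|j_m|$,
\[
|\Delta(c)-c|_\Omega\le C\big(M_1/n+M_1^{-3}+o(1)\big)|c|_\Omega .
\]
We choose $M_1$, and then $n$, so that this factor is at most $1/2$ and $M_1/n\le\eps_1$. Brouwer's theorem, applied to $c\mapsto(j_m,0,\dots,0)+c-\Delta(c)$, gives a solution in this ball.

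As $\delta\to0$ the supports of the $q_m$ shrink to the disjoint curves $\pi\gamma_{z_m^*}$. Hence $q'\defeq\sum_mq_m$ satisfies $\|q'\|\le C\eps_1$. For $p+q'$ we have $F_k(0)=0$ on every step through a site, including the steps which end in a jump.

Cut any other step into at most $C_n$ pieces, each meeting the support of at most one $q_m$ and having its endpoints away from these supports. Lemma \ref{l:bump} applies to each piece, and the errors add up because the perturbed flow is Lipschitz. The pieces are at distance at least $a_\nu/C$ from $\gamma_{z_\nu}$, where $a_\nu=B\sigma_m-|z_\nu-z_0|$. Summing \eqref{eq:kick} dyadically by means of \eqref{eq:count}, we see that group $m$ contributes at most
\[
C_n\sum_\nu|c_\nu|\big((1+a_\nu/\sigma_m)^{-1}+o(1)\big).
\]
For each $\nu$, either $a_\nu\ge B\sigma_m/2$ or $\Omega_\nu\ge(B/2)^{1/2}$. So the errors of all these pieces, measured in $|\cdot|_\Gamma$, have total size
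\begin{equation}\label{eq:E}
E\le C_n\big(B^{-1/2}+o(1)\big)\delta_1 .
\end{equation}

{\em Step 2: removing the errors.} In each control step choose one crossing of $S$, and attach to it a perturbation \eqref{eq:bump} of width $w=\delta_1/M_2$. Parametrize it by its first order effect $c_k$ at the end of the step, and set $c_k=0$ on the other steps. Let $q''$ be the sum of these perturbations and let $q=q'+q''$. We work in the ball
\begin{equation}\label{eq:ball}
|u|_\Gamma+|c|_\Gamma\le\eps_1w ,
\end{equation}
on which $\|q\|\le C\eps_1$. Let $L_k$ be the derivative at $0$ of the unperturbed Poincar\'e map, and write
\[
F_k(u_k)=L_ku_k+c_k+e_k(u,c).
\]

We have $dF_k=L_k+\cO(\eps_1)+o(1)$, so it remains to estimate $F_k(0)$. For this we cut the steps as in Step 1, separating also the pieces which meet $Z$, and apply Lemma \ref{l:bump} to those pieces. By (S1) the distances $d_\nu$ which occur for $q''$ are at least $\delta_1/C$. By \eqref{eq:count}, for each $\nu$,
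\[
\sum_{\text{blocks}}\ \sup_{\sigma\subset\text{block}}k_w(d_\nu(\sigma))\le C_nM_2^{-3}+o(1).
\]
Therefore
\begin{equation}\label{eq:err}
|e(u,c)|_\Gamma\le\big(C\eps_1+C_nM_2^{-3}+o(1)\big)\big(|u|_\Gamma+|c|_\Gamma\big)+CE .
\end{equation}

Next we show that the linear system $u_{k+1}-L_ku_k-c_k=e_k$ has a solution operator $e\mapsto(u,c)=Qe$ of norm at most $C$. For small $\delta$, bounded portions of $\Gamma$ are close to trajectories in $K$. By \eqref{eq:hit}, all steps of a block, except at most $C$ at each end, then lie in a neighbourhood of $\Lambda$ where the stable and unstable cone conditions hold. On these steps $(L_k)$ has a uniform exponential dichotomy. Solve the stable part forwards and the unstable part backwards, and propagate over the remaining steps. This solves the equations of all steps of the block other than its control step, with $\sup|u_k|\le C\sup|e_k|$. The equations of the control steps then define $c$.

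We may assume that $\eps_1$ is small compared with $1/C$. Choose $M_2$ so that $C_nM_2^{-3}\le\eps_1$. Then use \eqref{eq:E} to choose $B$, and finally $\delta$, so that $E\le\eps_1^2w$ and the terms $o(1)$ are at most $\eps_1$. By \eqref{eq:err} the continuous map $(u,c)\mapsto Qe(u,c)$ sends the ball \eqref{eq:ball} into itself. A fixed point gives a closed trajectory of $p+q$ on $\{p+q=0\}$. It passes within $o(1)$ of $S$, so it leaves $U$. This settles case (a).

In case (b) take a cycle through distinct basic sets. Its connecting trajectories are distinct, and together they cross $\tilde S$ finitely many times. The basic sets are transitive, so long pieces of these trajectories can be joined by trajectory segments in $\Lambda$. This gives a closed curve $\Gamma$ with a fixed number of jumps, which we make arbitrarily small and place at cutting points. Properties (S1) and \eqref{eq:count} hold for every sufficiently small $\delta_1$, with constants independent of the jumps. Take $q'=0$, fix $M_2$ and $\delta_1$, and make the total size $E$ of the jumps at most $\eps_1^2w$. Step 2 then applies as it stands. \hfill$\square$

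\section{Resolvent estimates}\label{s:res}

We first recall the quantum input. Let $F$ be an open symplectic map between finitely many open subsets of $T^*\RR$. Suppose that its trapped set $\cT$ is compact and hyperbolic, and that the topological pressure of minus the logarithm of the unstable Jacobian is negative. Let $T$ be a Fourier integral operator quantizing $F$, of norm at most $1+o(1)$ and microlocally unitary near $\cT$. Let $\alpha$ be a compactly supported symbol with $\|\alpha\|_\infty\asymp1$, whose derivatives grow at most like powers of $\log(1/h)$. The main estimate of \cite{V1} (see also \cite{V2}) gives $\gamma>0$ and $N(h)\sim c_0\log(1/h)$, determined by $F$, such that
\begin{equation}\label{eq:vac}
\|(T\Op(\alpha))^{N(h)}\|_{L^2\to L^2}\le Ch^\gamma\,\|\alpha\|_\infty^{N(h)} .
\end{equation}

\medskip\noindent{\em Proof that (i) implies (ii) and (iv).}
Since (i) is open, it is enough to consider $p$ itself. The flow preserves volume and $\Sigma$ is connected and noncompact, so no basic set is an attractor or a repeller. By \cite{BR} each $\Lambda_a$ then has volume zero and satisfies the pressure hypothesis above. Almost every point of $K$ is recurrent, and so lies in $\Lambda$. This proves (iv).

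For the same reason $\Lambda_a$ contains no stable or unstable arc, and so it is one-dimensional. Hence it has a finite system of Poincar\'e sections whose boundaries it avoids \cite[Proposition 2.1]{NSZ}. Let $F$ be the return map near the trace $\cT$ of $\Lambda_a$ on these sections, and let $\tau$ be the return time. Fix $\beta>0$ with $\beta c_0\max\tau<\gamma$ for all basic sets.

Let $P_\theta$ be obtained from $P$ by complex scaling, by a fixed small angle, outside a ball containing the support of $\chi$. Then $R_\chi=\chi(P_\theta-z)^{-1}\chi$. We claim that for some $M$ and all small $h$,
\begin{equation}\label{eq:poly}
\|(P_\theta-z)^{-1}\|\le h^{-M},\qquad|\Re z|\le h\log(1/h),\quad-\beta h\le\Im z\le h .
\end{equation}
Suppose not. Since $P_\theta-z$ is Fredholm of index zero, along a sequence $h\to0$ there are $z$ in this set and $u$ with $\|u\|=1$ and $(P_\theta-z)u=\cO(h^\infty)$. By ellipticity and propagation of singularities \cite[Chapter 6]{DZ}, $\WF(u)$ is a nonempty compact subset of $\Sigma$, invariant under the backward flow. So it meets $\Lambda$. As there are no cycles, we can choose a basic set $\Lambda_a$ meeting $\WF(u)$ such that no $\Lambda_b$ with $\Lambda_b\to\Lambda_a$ meets $\WF(u)$.

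Let $W$ be a small compact isolating neighbourhood of $\Lambda_a$. Every point of $\WF(u)$ close enough to $\Lambda_a$ has its whole backward trajectory in $W$. Otherwise the first exit points would accumulate at a point of $\WF(u)\cap\partial W$ whose forward trajectory stays in $W$. That trajectory would give $\Lambda_b\to\Lambda_a$ with $\Lambda_b\cap\WF(u)\neq\emptyset$.

We now pass to the sections, as in \cite[\S4]{NSZ}. Near each section $P$ is microlocally unitarily equivalent to $hD_t$, and $u$ becomes $e^{izt/h}v$, with $v$ a function on the section. Microlocally near $\cT$,
\[
v=T\Op(\alpha_z)v+\cO(h^\infty),\qquad\alpha_z=e^{iz\tau/h}\big(1+\cO(h^{1/2})\big),
\]
where $T$ is the monodromy operator at energy zero.

Near $\cT$, the set $\WF(v)$ lies in the local unstable set $W^+$ of $\cT$. For $\lambda<1$ close to $1$, the function $r=\sup_{k\ge0}\lambda^{-k}\dist(F^{-k}\cdot,\cT)$ is continuous on $W^+$ and satisfies $r\circ F^{-1}\le\lambda r$. For small $r_0$, take a cutoff $0\le b\le1$ supported near $\cT$, equal to $1$ near $W^+\cap\{r\le\lambda r_0\}$, whose support meets $W^+$ only in $\{r<r_0\}$. Then $v'=\Op(b)v$ satisfies
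\[
v'=\Op(b)T\Op(\alpha_z)v'+\cO(h^\infty)
\]
globally. By Egorov's theorem this operator has the form $T\Op(\alpha)+\cO(h^\infty)$, with $\|\alpha\|_\infty\le e^{\beta\max\tau}+o(1)$. We iterate $N(h)$ times, which multiplies the errors by at most a power of $h^{-1}$. By \eqref{eq:vac} and the choice of $\beta$ we get $v'=\cO(h^\infty)$. Hence $\WF(u)\cap\Lambda_a=\emptyset$. This contradiction proves \eqref{eq:poly}.

We finish with the maximum principle, as in \cite{TZ,Bu}. Put $l=\log(1/h)$, take $|x_0|\le h$, and consider
\[
e^{-(z-x_0)^2/h^2}\,h^{iMz/(\beta h)}\,R_\chi(z,h),\qquad|\Re z|\le hl,\quad-\beta h\le\Im z\le h/l .
\]
On the upper side this is $\cO(l/h)$, because $P$ is self-adjoint. On the other three sides it is $\cO(1)$ by \eqref{eq:poly}. So it is $\cO(l/h)$ inside. Taking $\Re z=x_0$ gives \eqref{eq:res} with $c=M/\beta$. \hfill$\square$

\medskip\noindent{\em End of the proof of the theorem.}
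Clearly (ii) implies (iii). Suppose that (i) fails. By Proposition \ref{p:dyn}, every neighbourhood of $p$ contains a symbol $p_1$ with an elliptic closed trajectory $\gamma$. By \eqref{eq:real}, $\tr M_\theta$ is not constant. So Lemma \ref{l:franks} gives arbitrarily small $q$ for which the continuation of $\gamma$ to $p_1+q$ has a different trace. For a suitable $s\in[0,1]$, the symbol $p_2=p_1+sq$ therefore has an elliptic closed trajectory with Diophantine rotation number.

A Diophantine elliptic fixed point of a smooth area preserving map is surrounded by a set of invariant curves of positive measure \cite{FK}. Hence the trapped set of $p_2$ has positive volume, and (iv) fails.

An elliptic closed trajectory with irrational rotation number carries Gaussian beam quasimodes to all orders \cite{Ra}. Let $h_j\to0$ solve their quantization condition at energy zero. We obtain functions $u_j$, supported where $\chi=1$, with $\|u_j\|=1$ and $P_2(h_j)u_j=\cO(h_j^\infty)$. Unless $0$ is a pole, $u_j=R_\chi(0,h_j)P_2(h_j)u_j$. In either case (iii) fails. Finally, compactly supported $\cO(h^\infty)$ quasimodes produce resonances within $\cO(h^\infty)$ of their energy \cite{TZ}. This is the last assertion of the theorem. \hfill$\square$

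\medskip\noindent{\bf Remark.}
The result has three limitations. First, it is two-dimensional: this is used in \eqref{eq:vac}, in \eqref{eq:theta}, and in summing $k_w$ over the strands. We prove nothing about removing the pressure condition in higher dimensions. Second, the topology is $C^2$, as in \cite{Ne,CM}, and we do not know whether $C^\infty$ stability already forces (i). Third, the perturbation may contain a small magnetic potential even when $p$ has none. The factor $\ell^2$ in \eqref{eq:bump} uses it to separate a trajectory from a nearby one running in the opposite direction. Whether perturbations of $g$ and $V$ alone suffice remains open.

\end{document}
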